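# Bolthausen–Sznitman universality for sample genealogies of non-critical multitype branching processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample individuals, with type-dependent weights, from a large continuous-time multitype Bienaymé–Galton–Watson population. The type space is arbitrary and the model may vary with the sampling time. We assume bounded rates and uniformly integrable offspring weights. We prove that, at all but a vanishing fraction of sampling times and on every diverging time scale, either the growth rate vanishes or every limit of the genealogy obeys the seating rule of the Bolthausen–Sznitman coalescent. The clock on each lineage is its excess rate of generations divided by the growth rate.

The genealogy converges to a deterministically time-changed Bolthausen–Sznitman coalescent exactly when this ratio satisfies a law of large numbers, and samples of size three decide whether it does. For birth–death–mutation processes in slowly varying fitness landscapes we compute the clock, which depends on the sampling scheme. The proof derives Ghirlanda–Guerra identities from invariance under time translation.

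## 1. Introduction and main results

In a continuous-time multitype Bienaymé–Galton–Watson (MBGW) process, the type of an individual governs its reproduction. We let types range over an arbitrary measurable space $E$. An individual of type $x$ lives for an exponential time of rate $\alpha(x)$. It is then replaced by children of types $Y_1,\dots,Y_\nu$, whose joint law $\mathrm P_x$ depends on $x$. Individuals evolve independently. We assume that $\sup_x\mathrm E_x[\nu]<\infty$ and that the initial population is non-empty, possibly random, and of finite mean size.

Let $\mathcal N_t$ be the population at time $t$ and $(\mathcal F_t)$ the natural filtration. Write $X_u$ and $D_u$ for the type and death time of $u$, and $u\preceq v$ if $v=u$ or $v$ descends from $u$. Let $\mathbb P^t=\mathbb P(\,\cdot\mid\mathcal N_t\ne\emptyset)$.

Angtuncio Hernández, Harris and Pardo [2] considered critical irreducible processes with finitely many types and finite variance. They showed that the limiting genealogy of a sample is binary and universal, and is the same for three sampling schemes. Our aim is to find what is universal away from criticality. With a fixed finite irreducible set of types, the lineages of a supercritical sample separate at bounded times. With infinitely many types, or with parameters that depend on the sampling time, selection among types can spread the splitting times over long periods. We show that these splits always follow the same rule.

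Fix a weight function $w:E\to(0,\infty)$; the choice $w\equiv1$ gives uniform sampling. Put
$$Z_t=\sum_{u\in\mathcal N_t}w(X_u),\qquad G_t(u)=\frac{w(X_u)}{Z_t},\qquad \pi_t=\max_{u\in\mathcal N_t}G_t(u).$$
Under $\mathrm P_x$, let $R=\sum_{i\le\nu}w(Y_i)/w(x)$.

We consider a sequence of such models, indexed by $n$, with sampling times $T=T_n\to\infty$. Everything may depend on $n$, which we suppress. Limits are as $n\to\infty$. Our standing assumption is

**(H)** *The rates $\alpha(x)$ are bounded, and the laws of $R$ are uniformly integrable, uniformly in $x$ and $n$.*

The mean generator is $\mathcal M\psi(x)=\alpha(x)\big(\mathrm E_x\sum_i\psi(Y_i)-\psi(x)\big)$. Under (H), the functions $g=\mathcal Mw/w$ and $g_2=\mathcal M^2w/w$ are uniformly bounded. Writing $g(u)$ for $g(X_u)$, set
$$\Lambda_t=G_t(g),\qquad V_t=G_t(g_2)-\Lambda_t^2 .$$
These are the first two derivatives at $h=0$ of $\log\mathbb E[Z_{t+h}\mid\mathcal F_t]$. Thus $\Lambda_t$ is the current growth rate and $V_t$ is its acceleration. We will use the condition

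**(H1)** *$\pi_T\to0$ in $\mathbb P^T$-probability, and $\mathbb E^T[V_T]\to0$.*

For uniform sampling, the first part says only that the population is large. Theorem 3 shows that the second part excludes only a negligible set of sampling times.

Under $\mathbb P^T$ and given $\mathcal F_T$, draw $v_1,v_2,\dots$ independently from $G_T$. Since $\pi_T\to0$, any fixed number of them are distinct with high probability. Our results therefore also cover the uniform and weighted schemes without replacement of [2], with positive weights.

Let $\sigma_{ij}$ be the time up to which $v_i$ and $v_j$ have the same ancestor. It equals $0$ if they have different founders and $T$ if $v_i=v_j$. Let $N_i(t)$ be the number of deaths among the ancestors of $v_i$ up to time $t$, and let $X_i(t)$ be the type of its ancestor at time $t$. The *excess number of generations* on the $i$-th lineage is
$$A_i(t)=N_i(t)-\int_0^t\alpha(X_i(r))\,dr .$$
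Choose any scale $\ell=\ell_n\to\infty$ with $\ell\le T$, and put
$$\bar\sigma_{ij}=\min(\sigma_{ij}/\ell,1),\qquad \bar A_i(s)=A_i(s\ell)/\ell,\quad s\in[0,1].$$
Since the initial population may be random, the origin of time can be moved. Every window of diverging length in $[0,T]$ is therefore covered.

**Theorem 1.** *Assume (H) and (H1). Every subsequence has a further subsequence along which $(\Lambda_T,(\bar\sigma_{ij})_{i,j\ge1},(\bar A_i)_{i\ge1})$ converges in law, with the $\bar A_i$ viewed in the Skorokhod space. Let $(\Lambda,(S_{ij}),(a_i))$ be any such limit, and let $\mathcal G_k=\sigma(\Lambda,S_{ij},a_i:i,j\le k)$. There are random distribution functions $m_i$ on $[0,1]$ such that*
$$a_i(s)=\Lambda\int_0^sm_i(r)\,dr .\tag{1}$$
*Almost surely on $\{\Lambda\ne0\}$, for all $k\ge1$, $i\le k$ and $s\in[0,1)$,*
$$\mathbb P(S_{i,k+1}>s\mid\mathcal G_k)=\frac{\#\{j\le k:S_{ij}>s\}-m_i(s)}{k}.\tag{2}$$

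Rule (2) is the Chinese restaurant rule of the Bolthausen–Sznitman coalescent, with a *clock* $m_i$ carried by each lineage. For $k=1$ it says that $m_1$ is the conditional distribution function of $S_{12}$. Hence the generations along a single lineage determine the law of the time at which it splits from another.

**Corollary 1.** *The following hold on $\{\Lambda\neq0\}$.*

1. *Given $(\Lambda,a_1)$, the times $S_{12},S_{13},\dots$ form a Blackwell–MacQueen Pólya sequence with base measure $dm_1$.*
2. *Almost surely, every branch point of the limiting tree at a time in $[0,1)$ has infinitely many branches.*

The binary genealogies of the critical case are thus impossible when $\Lambda\ne0$. Time homogeneity is essential here: a critical population that is made supercritical from outside, shortly before $T$, keeps its binary genealogy.

We next ask when there is a single deterministic clock. Let $c_{ij}$ be the time at which $i$ and $j$ merge in the Bolthausen–Sznitman coalescent [7]. For a distribution function $m$ on $[0,1]$, let $\mathrm{BS}(m)$ be the law of the array
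$$S_{ij}=\inf\{s:m(s)\ge e^{-c_{ij}}\}\quad(i\ne j),\qquad S_{ii}=1 .$$
When $0<m(s)<1$, the ancestral partition at time $s$ has Poisson–Dirichlet $(m(s),0)$ frequencies.

**Theorem 2.** *Assume (H) and (H1), and that $1/|\Lambda_T|$ is tight. For a distribution function $m$ on $[0,1]$, the following are equivalent.*

(a) *For every $s\in[0,1]$, $\bar A_1(s)/\Lambda_T\to\int_0^sm(r)\,dr$ in probability.*

(b) *For every $k$, $(\bar\sigma_{ij})_{i,j\le k}$ converges in law to the restriction of $\mathrm{BS}(m)$ to $\{1,\dots,k\}$.*

(c) *The convergence in (b) holds for $k=3$.*

By (1), any deterministic limit of $\bar A_1/\Lambda_T$ has the form given in (a). A law of large numbers for one lineage therefore determines the genealogy of every sample.

**Theorem 3.** *Assume (H).*

1. *Let $I_n$ be bounded intervals with $\inf I_n\to\infty$, $|I_n|\to\infty$ and $\sup_{t\in I_n}\mathbb E^t[\pi_t]\to0$. There are sets $I_n'\subset I_n$ with $|I_n'|/|I_n|\to1$ such that (H1) holds for every choice of $T_n\in I_n'$.*
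2. *If $\pi_T\to0$ in probability and $\mathbb E^T[Z_{T+h}/Z_T]\to e^{\lambda h}$ for all $h\in[0,1]$, then (H1) holds and $\Lambda_T\to\lambda$ in probability.*

Our last result computes the clock for a population adapting in a fitness landscape. Here the models are indexed by $T$, we take $\ell=T$ and $E=\mathbb Z^d$, and there is one founder at $0$. An individual at $x$ splits into two individuals at $x$ at rate $b(x/T)$, and dies childless at rate $c(x/T)$. At rate $\nu_\xi$ it is replaced by one individual at $x+\xi$. The steps $\xi$ range over a finite symmetric set spanning $\mathbb R^d$, and $\nu_\xi=\nu_{-\xi}>0$.

We assume that $b$ and $c$ are bounded and uniformly continuous, and that $\rho=b-c$ satisfies $\rho(0)>0$. The weights are $w(x)=e^{TW(x/T)}$, where $W\in C^1(\mathbb R^d)$ has bounded gradient.

Let $\mathsf H(p)=\sum_\xi\nu_\xi(e^{p\cdot\xi}-1)$, and let $\mathsf L$ be its Legendre transform. For an absolutely continuous path $f$ with $f(0)=0$, put
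$$J_t(f)=\int_0^t\big(\rho(f(s))-\mathsf L(f'(s))\big)\,ds .$$
Call $f$ *feasible* if $J_t(f)\ge0$ for all $t\in[0,1]$.

**Theorem 4.** *Suppose that $J_1(f)+W(f(1))$ has a unique maximiser $f$ among feasible paths, that $J_1(f)>0$, and that*
$$\lambda:=\rho(f(1))+\mathsf H(\nabla W(f(1)))\ne0 .$$
*Then, under $\mathbb P^T$, the genealogy $(\sigma_{ij}/T)$ converges in law to $\mathrm{BS}(m)$, where*
$$m(s)=\frac{\rho(f(s))+\mathsf H(\nabla\mathsf L(f'(s)))}{\lambda}\qquad\text{for almost every }s.$$

The clock is thus the normalised energy of the optimal path. In Section 3.6 we solve a linear landscape explicitly. There the clock increases continuously over a macroscopic interval and depends on the sampling weights.

We do not treat diffusing types, competition, or sampling with a prescribed type configuration. When the clocks are random, we do not identify their joint law.

The strategy is as follows. Advance the subtree of one ancestor by a short time $h$. Seen from its root, this adds a generation with probability about $\alpha h$. Seen from its leaves, it multiplies the weight of the subtree by about $e^{\Lambda_Th}$. Equating the two effects gives (1) and (2) together. Section 2 proves this identity at finite $T$, and Section 3 proves the theorems.

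### 1.1. Related literature

Universal sample genealogies of critical processes were obtained in [16, 17] for one type, in [2] for finitely many types, and in [13] for general types. Fixed-time formulas for finitely many types are given in [3]. For fixed supercritical processes, see [18, 19].

The Bolthausen–Sznitman coalescent was predicted to govern populations under strong selection in [9, 20]. It has been established in particular models, notably in [5, 21]. These works concern populations of roughly constant size. Our results concern freely branching populations and do not depend on a particular model.

Identities of the form (2) are due to Ghirlanda and Guerra [14], and are closely related to stochastic stability [1]. The closest precedent for our argument is the work of Bovier and Kurkova [8], who used such identities to obtain the Bolthausen–Sznitman structure of the continuous random energy model. They rely on Gaussian integration by parts and on differentiating the limiting free energy. Here there is no Gaussian field and no perturbation, and time translation takes their place.

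Cheek and Johnston [11] computed the reproduction rate along a sampled lineage for one type, and observed that it increases with time in the supercritical case. Theorem 1 identifies the increase, on diverging scales, with the distribution function of a splitting time. The Poisson–Dirichlet clone frequencies found in tumour models [12], whose parameter is a ratio of growth rates, agree with (1).

The constrained variational problem in Theorem 4 is known to give the growth exponent in closely related models [4, 10]. Our large deviation estimates follow the usual approach to that problem. The new conclusion is the genealogy.

## 2. Spines and changes of time

### 2.1. Reduction to a constant rate

Let $\alpha>0$ be a constant bounding all rates. At the additional rate $\alpha-\alpha(x)$, replace an individual of type $x$ by one child of the same type. This preserves (H) and does not change $\mathcal M$, $Z_t$, $G_t$ or $\sigma_{ij}$.

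Given the original forest and the sample, the added events along a lineage form a Poisson process. So $A_i$ changes by a compensated Poisson process of intensity at most $\alpha$. By Doob's inequality, $\bar A_i$ changes by $O(\ell^{-1/2})$ in $L^2$, uniformly on $[0,1]$. **Until Section 3.5 we therefore assume $\alpha(x)\equiv\alpha$.**

Write $\mathcal M=\alpha(Q-I)$, where $Q$ is the mean offspring operator. Choose $K\ge1$ with $Qw\le Kw$ for all $n$. The mean semigroup $M_r=e^{-\alpha r}\sum_j(\alpha r)^jQ^j/j!$ satisfies
$$e^{-\alpha r}w\le M_rw\le e^{\alpha Kr}w .$$
Define
$$\epsilon(p)=\sup_{x,n}\mathrm E_x\big[(R+1)\min(1,(R+1)p)\big],\qquad\delta_t=\mathbb E^t[\epsilon(\pi_t)].$$
By (H), $\epsilon$ is bounded and $\epsilon(p)\to0$ as $p\to0$.

Below, $\varphi$ is a $C^2$ function, bounded together with its first two derivatives. Constants, including those in $O(\cdot)$, depend only on $k$, $\varphi$ and the bounds in (H), unless stated otherwise.

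### 2.2. The forward equation

Fix $t$, and let $\langle\cdot\rangle$ denote the average over independent samples $v_1,v_2,\dots$ from $G_t$. Let $\Psi$ be an $\mathcal F_t$-measurable function on $\mathcal N_t^k$ with $|\Psi|\le1$, and put $\Phi=\varphi(\Lambda_t)\langle\Psi\rangle$.

For $y\in\mathcal N_t$, let $\Phi^y$ be the same quantity after $y$ has been replaced by a random family of children. Here $\Psi$ takes the same value at a child as at $y$, and $\Phi^y=0$ if the population becomes empty. For $\mathcal S\subset\mathcal N_t$, set
$$\Delta(\mathcal S)=\varphi(\Lambda_t)\sum_{j\le k}g(v_j)\mathbf 1_{\mathcal S}(v_j)+\big[\varphi'(\Lambda_t)(g_2-\Lambda_tg)-k\varphi(\Lambda_t)g\big](v_{k+1})\,\mathbf 1_{\mathcal S}(v_{k+1}).$$

**Lemma 1.** *On $\{\mathcal N_t\neq\emptyset\}$,*
$$\alpha\sum_{y\in\mathcal S}\mathbb E[\Phi^y-\Phi\mid\mathcal F_t]=\langle\Psi\,\Delta(\mathcal S)\rangle+O\big(G_t(\mathcal S)\,\epsilon(\pi_t)\big).$$

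*Proof.* Write $G=G_t$ and $p=G(y)$. Let $\beta$ be the signed measure with mass $-1$ at $y$ and mass $w(Y_i)/w(X_y)$ at its $i$-th child. Its total variation is $R+1$, and $\beta(1)=R-1$. The new sampling measure is
$$G'=\frac{G+p\beta}{1+p\beta(1)}.$$

Let $z=(R+1)p$. If $z\le1/2$, then $G'-G=p(\beta-\beta(1)G)+O(z^2)$ in total variation. The map $G\mapsto\varphi(G(g))\,G^{\otimes k}(\Psi)$ has bounded first and second derivatives on probability measures. Hence
$$\Phi^y-\Phi=p\,\varphi(\Lambda_t)\beta(1)\Big(\sum_{j\le k}\langle\Psi\mid v_j=y\rangle-k\langle\Psi\rangle\Big)+p\,\varphi'(\Lambda_t)\langle\Psi\rangle\big(\beta(g)-\Lambda_t\beta(1)\big)+O(z\min(1,z)).$$
This also holds for $z>1/2$, because each term is then $O(z)$.

Now $\alpha\mathrm E[\beta(1)]=g(y)$ and $\alpha\mathrm E[\beta(g)]=g_2(y)$, while $\mathrm E[z\min(1,z)]\le p\,\epsilon(\pi_t)$. Summing over $y\in\mathcal S$ gives the result. ∎

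### 2.3. The time-translation identity

Give the founders generation $0$. Let $\tau_i(j)$ be the death time of the ancestor of $v_i$ in generation $j$, with $\tau_i(j)=\infty$ if $j$ exceeds the generation of $v_i$. Put $\bar\tau_i(j)=\min(\tau_i(j)/\ell,1)$.

A function $F$ of $(v_1,\dots,v_k)$ is *admissible* if $|F|\le1$ and $F$ is a Lipschitz function of finitely many of the variables $\bar\sigma_{ii'}$ and $\bar\tau_i(j)$, with $i,i'\le k$. Let $L_F$ be its Lipschitz constant for the supremum norm.

Each of these variables equals $0$, $1$ or $\min(D_y/\ell,1)$, where the alternative and the individual $y$ are determined by the discrete family tree. For $\bar\sigma_{ii'}$, the individual $y$ is the last common ancestor. This description defines $F$ on any tuple of individuals, and has two consequences.

**(P1)** Moving every death time by at most $h$ changes $F$ by at most $L_Fh/\ell$.

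**(P2)** On a tuple of individuals alive at or after time $T$, $F$ has the same value as on the tuple of their ancestors at time $T$.

For $s\in[0,1)$, let $\Delta_s$ be $\Delta(\mathcal S)$ at time $T$, where $\mathcal S$ consists of the individuals that share the ancestor of $v_1$ at time $s\ell$. Thus $\mathbf 1_{\mathcal S}(v_j)=\mathbf 1\{\bar\sigma_{1j}>s\}$.

**Proposition 1.** *For admissible $F$ and bounded measurable $\chi$,*
$$\mathbb E^T\Big[\varphi(\Lambda_T)F\int_0^1\chi\,d\bar A_1\Big]=\int_0^1\chi(s)\,\mathbb E^T[F\Delta_s]\,ds+O\Big(\Big(\frac{L_F}{\ell}+\delta_T\Big)\int_0^1|\chi|\Big).\tag{3}$$

*Proof.* The model is fixed throughout this proof, and we may assume $|\varphi|\le1$. For an individual $u$, define a function of the forest $\omega$ by
$$\Phi_u=\varphi(\Lambda_T)\big\langle F\,\mathbf 1\{v_1\succeq u\}\big\rangle,$$
with $\Phi_u=0$ if $\mathcal N_T=\emptyset$.

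For $u\in\mathcal N_t$, let $\omega^{u,t}$ be the forest in which the life of $u$ is shortened to end at $t$, all other lifetimes being unchanged. A living individual dies at rate $\alpha$, and its remaining lifetime is independent of everything else. Summing over the ancestors of $v_1$ therefore gives
$$\mathbb E\Big[\varphi(\Lambda_T)F\int_0^1\chi\,d\bar A_1;\ \mathcal N_T\ne\emptyset\Big]=\int_0^1\chi(s)\,B(s\ell)\,ds,\tag{4}$$
where
$$B(t)=\alpha\,\mathbb E\sum_{u\in\mathcal N_t}\big(\Phi_u(\omega^{u,t})-\Phi_u(\omega)\big).$$

Fix $t<\ell$. Let $\omega^{u,t,h}$ be the forest in which each death time $D$ in the subtree of $u$, including that of $u$, is replaced by $\max(t,D-h)$. We compute in two ways the limit
$$\lim_{h\downarrow0}\frac1h\,\mathbb E\sum_{u\in\mathcal N_t}\big(\Phi_u(\omega^{u,t,h})-\Phi_u(\omega)\big).\tag{5}$$

*From the root.* Condition on $\mathcal F_t$. With probability $e^{-\alpha h}$, the individual $u$ survives to $t+h$, and then $\omega^{u,t,h}$ has the conditional law of $\omega$. With probability $\alpha h+o(h)$, it dies by $t+h$ and none of its children does. In that case $\omega^{u,t,h}$ has the conditional law of $\omega^{u,t}$, up to $o(1)$ in total variation. The remaining event has probability $o(h)$.

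Each conditional difference quotient is bounded by $2\alpha$, and $\mathbb E|\mathcal N_t|<\infty$. So (5) equals $B(t)$.

*From the leaves.* The population at time $T$ in $\omega^{u,t,h}$ consists of the descendants of $u$ in $\mathcal N_{T+h}$, together with the members of $\mathcal N_T$ outside the subtree of $u$. Let $\Phi_u^h$ be computed from this population, but with the original death times.

By (P1), $|\Phi_u(\omega^{u,t,h})-\Phi_u^h|$ is at most $L_Fh/\ell$ times the share of the weight held by the descendants of $u$. The sum of these shares over $u$ is at most $|\mathcal N_t|$, and tends almost surely to $\mathbf 1\{\mathcal N_T\neq\emptyset\}$ as $h\downarrow0$. Replacing $\Phi_u(\omega^{u,t,h})$ by $\Phi_u^h$ thus changes (5) by at most $(L_F/\ell)\,\mathbb P(\mathcal N_T\ne\emptyset)$.

Let $\mathcal S_u=\{y\in\mathcal N_T:y\succeq u\}$. The quantity $\Phi_u^h$ differs from $\Phi_u$ only if some $y\in\mathcal S_u$ dies in $(T,T+h]$. By (P2),
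$$\frac1h\mathbb E[\Phi_u^h-\Phi_u\mid\mathcal F_T]\longrightarrow\alpha\sum_{y\in\mathcal S_u}\mathbb E[\Phi_u^y-\Phi_u\mid\mathcal F_T],$$
and the left side is bounded by $2\alpha|\mathcal S_u|$. Apply Lemma 1 with $\Psi=F\mathbf 1\{v_1\succeq u\}$ and $\mathcal S=\mathcal S_u$, and sum over $u$. We obtain
$$B(t)=\mathbb P(\mathcal N_T\neq\emptyset)\Big(\mathbb E^T[F\Delta_{t/\ell}]+O(L_F/\ell+\delta_T)\Big).$$
Substituting in (4) completes the proof. ∎

## 3. Proof of the main results

### 3.1. Asymptotic formulas for the youngest families

We show that $g$ and $g_2$ can be replaced in (3) by $\Lambda_T$ and $\Lambda_T^2$. Fix $r\ge1$ and put $t=T-r$. For $u\in\mathcal N_t$ and bounded $\psi$, let
$$Z^u(\psi)=\sum_{v\in\mathcal N_T,\,v\succeq u}w(X_v)\psi(X_v).$$

**Lemma 2.** *Assume (H) and that $\pi_T\to0$ in $\mathbb P^T$-probability. Under $\mathbb P^t$, both $\pi_t$ and $\max_uZ^u(1)/Z_t$ tend to $0$ in probability. For uniformly bounded $\psi$,*
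$$\frac1{Z_t}\sum_{u\in\mathcal N_t}\big(Z^u(\psi)-M_r(w\psi)(X_u)\big)\to0\quad\text{in }L^1(\mathbb P^t).$$
*Moreover, $\|\mathbb P^t-\mathbb P^T\|_{TV}\to0$.*

*Proof.* Given $\mathcal F_t$, a heaviest individual is still alive at $T$ with probability $e^{-\alpha r}$. Independently, the descendants of the others weigh at most $2e^{\alpha Kr}Z_t$ with probability at least $1/2$. Hence, for $\theta>0$,
$$\mathbb P^T\Big(\pi_T\ge\frac{\theta}{1+2e^{\alpha Kr}}\Big)\ge\tfrac12e^{-\alpha r}\,\mathbb P^t(\pi_t\ge\theta),$$
so $\pi_t\to0$.

Fix $B\ge1$. At each death in $(t,T]$ with $R>B$, delete the children and their progeny. Let $\tilde Z^u$ be the weight that remains in the family of $u$. Duhamel's formula gives
$$\mathbb E[Z^u(1)-\tilde Z^u\mid\mathcal F_t]\le\alpha re^{\alpha Kr}\,w(X_u)\sup_{x,n}\mathrm E_x[R;R>B].$$
The square of the weight of a truncated family has drift at most $\alpha(2B+B^2)$ times itself. So
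$$\mathbb E[(\tilde Z^u)^2\mid\mathcal F_t]\le C_{B,r}\,w(X_u)^2.$$

The families are conditionally independent, and $\sum_uw(X_u)^2\le\pi_tZ_t^2$. Letting $n\to\infty$ and then $B\to\infty$ proves the assertions about $Z^u$. Finally, $M_rw\ge e^{-\alpha r}w$, so the case $\psi=1$ gives $\mathbb P^t(\mathcal N_T\ne\emptyset)\to1$. ∎

**Lemma 3.** *Under the assumptions of Lemma 2, $\liminf\mathbb E^T[V_T]\ge0$. Suppose also that (H1) holds. Let $F$ be admissible, with $k$ fixed and $L_F$ bounded along the sequence. Then, for continuous $\phi$ and $j\le k$,*
$$\mathbb E^T\big[\phi(\Lambda_T)F\,(g(v_j)-\Lambda_T)\big]\to0,\qquad\mathbb E^T\big[\phi(\Lambda_T)F\,(g_2(v_j)-\Lambda_T^2)\big]\to0 .$$

*Proof.* Put $\gamma=M_r(wg)/M_rw$ and $\gamma_2=M_r(wg_2)/M_rw$. For fixed $x$, let $N$ be a random integer with $\mathrm P(N=i)$ proportional to $(\alpha r)^iQ^iw(x)/i!$. Shifting the index in the series for $M_r$ gives
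$$\gamma(x)=\frac{\mathrm EN}{r}-\alpha,\qquad\gamma_2(x)=\mathrm E\Big[\Big(\frac Nr-\alpha\Big)^2\Big]-\frac{\mathrm EN}{r^2}.$$
Since $\gamma+\alpha\le\alpha K$, it follows that
$$\gamma_2-\gamma^2+\alpha K/r\ge0.\tag{6}$$

Let $\zeta=\sum_{u\in\mathcal N_t}M_rw(X_u)$. Define a probability measure on $\mathcal N_t$ by $\Gamma(u)=M_rw(X_u)/\zeta$, and put $\Lambda'=\Gamma(\gamma)$. By Lemma 2, $\Lambda_T-\Lambda'$ and $G_T(g_2)-\Gamma(\gamma_2)$ tend to $0$ in probability. Therefore
$$\mathbb E^T[V_T]+\frac{\alpha K}r=\mathbb E^t\Big[\Gamma\Big(\gamma_2-\gamma^2+\frac{\alpha K}r\Big)\Big]+\mathbb E^t\big[\Gamma\big((\gamma-\Lambda')^2\big)\big]+o(1).$$
Both expectations on the right are nonnegative, the first by (6). Since $r$ is arbitrary, $\liminf\mathbb E^T[V_T]\ge0$. Under (H1), each has upper limit at most $\alpha K/r$, and hence
$$\limsup\mathbb E^t\big[\Gamma\big(|\gamma-\Lambda'|+|\gamma_2-\Lambda'^2|\big)\big]\le C/\sqrt r.\tag{7}$$

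Let $u_i$ be the ancestor of $v_i$ at time $t$. We claim that, for uniformly bounded $\psi$ and uniformly bounded $\mathcal F_t$-measurable $\Psi$,
$$\mathbb E^T[\Psi(u_1,\dots,u_k)\psi(v_j)]=\mathbb E^t\sum_{\mathbf u\in\mathcal N_t^k}\Psi(\mathbf u)\frac{M_r(w\psi)}{M_rw}(X_{u_j})\prod_{i\le k}\Gamma(u_i)+o(1).\tag{8}$$

To see this, let $\Sigma$ be the sum of $\zeta^{-k}\Psi\,\psi(v_j)\prod_iw(X_{v_i})$ over the tuples in $\mathcal N_T^k$ with distinct ancestors at time $t$. Define $\Sigma_0$ in the same way with $\Psi=\psi=1$. By independence, $\mathbb E[\Sigma\mid\mathcal F_t]$ is the sum in (8) restricted to distinct $u_i$. The restriction is negligible because $\max_u\Gamma(u)\to0$.

By Lemma 2, $\Sigma-\langle\Psi\psi(v_j)\rangle\to0$ and $\Sigma_0\to1$ in probability. Since $\Sigma_0\ge0$ and $\mathbb E^t\Sigma_0\le1$, we have $\Sigma_0\to1$ in $L^1$. As $|\Sigma|\le C\Sigma_0$, the first convergence also holds in $L^1$. This proves (8).

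Truncating all death times at $t$ changes $F$ by at most $L_Fr/\ell\to0$, and makes it an $\mathcal F_t$-measurable function of $(u_1,\dots,u_k)$. Make this change, replace $\Lambda_T$ by $\Lambda'$, and apply (8) with $\psi=1,g,g_2$. By (7), both expectations in the statement have upper limit $O(r^{-1/2})$ in absolute value. Let $r\to\infty$. ∎

### 3.2. Proof of Theorem 1

Let $\mu_i$ be the measure on $[0,1]$ with mass $1/\ell$ at each point $\tau_i(j)/\ell\le1$. Then $d\bar A_i=d\mu_i-\alpha\,ds$. Proposition 1 with $F=\varphi=1$ gives
$$\mathbb E^T[\mu_i(I)]\le C|I|\quad\text{for every interval }I.\tag{9}$$
Thus $(\Lambda_T,(\bar\sigma_{ij}),(\mu_i))$ is tight, for the weak topology on measures. Pass to a subsequence with limit $(\Lambda,(S_{ij}),(\mu_i^\infty))$. The limiting measures also satisfy (9).

We need uniform integrability of $\mu_1([0,1])$. Fix $x>0$ and $\theta\in(0,1)$. Let $F$ be the function of $\bar\tau_1(\lfloor x\ell\rfloor)$ that equals $1$ on $[0,1-\theta]$, vanishes at $1$, and is linear in between. Then $F=1$ when $\mu_1([0,1-\theta])>x$, and $F=0$ when $\mu_1([0,1])\le x$. By (3) and (9),
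$$\mathbb E^T(\mu_1([0,1])-x)_+\le\mathbb E^T[F\mu_1([0,1])]+C\theta\le C\,\mathbb E^T[F]+C\theta+o(1)\le C/x+C\theta+o(1).$$
Since $\theta$ is arbitrary, this gives the required uniform integrability.

Let $|\chi|\le1$ be continuous. The function $F\int_0^1\chi(s)\mathbf 1\{\bar\sigma_{1j}>s\}\,ds$ is admissible for $k+1$ individuals, with Lipschitz constant at most $L_F+1$. Also
$$g_2-\Lambda_Tg=(g_2-\Lambda_T^2)-\Lambda_T(g-\Lambda_T).$$
Since $\delta_T\to0$, Lemma 3 turns (3) into
$$\mathbb E^T\Big[\varphi(\Lambda_T)F\!\int\!\chi\,d\bar A_1\Big]=\mathbb E^T\Big[\varphi(\Lambda_T)\Lambda_TF\!\int_0^1\!\chi(s)\Big(\sum_{j\le k}\mathbf 1\{\bar\sigma_{1j}>s\}-k\mathbf 1\{\bar\sigma_{1,k+1}>s\}\Big)ds\Big]+o(1).\tag{10}$$

We have $\bar\tau_i(\lfloor x\ell\rfloor)=1\wedge\inf\{s:\mu_i([0,s])>x\}$. For $x$ outside a countable set, this functional is almost surely continuous at $\mu_i^\infty$. Its values on a countable dense set of such $x$ determine $\mu_i^\infty$, since $\mu_i^\infty(\{1\})=0$ almost surely.

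We may therefore pass to the limit in (10) for a class of functions $\varphi(\Lambda)F$ that is measure-determining for $(\Lambda,S_{ij},\mu_i^\infty:i,j\le k)$. Put $a_i(s)=\mu_i^\infty([0,s])-\alpha s$. We obtain, almost surely as measures on $[0,1]$,
$$da_1=\Lambda\Big(\#\{j\le k:S_{1j}>s\}-k\,\mathbb P(S_{1,k+1}>s\mid\mathcal G_k)\Big)\,ds.\tag{11}$$

In particular $\mu_1^\infty$ has no atoms, and by exchangeability neither does any $\mu_i^\infty$. Weak convergence of the measures then gives uniform convergence of their distribution functions, and hence the asserted convergence of the $\bar A_i$.

Taking $k=1$ in (11) gives (1), with $m_1(s)=\mathbb P(S_{12}\le s\mid\mathcal G_1)$. On $\{\Lambda\ne0\}$, comparing this with (11) for general $k$ gives (2) for $i=1$ and almost every $s$. Both sides are right-continuous, so (2) holds for all $s\in[0,1)$. Exchangeability gives the other indices. ∎

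*Proof of Corollary 1.* By (2), the conditional law of $S_{1,k+1}$ given $\mathcal G_k$ is $k^{-1}(dm_1+\sum_{j=2}^k\delta_{S_{1j}})$. This is the Pólya rule of [6].

For the second part it suffices to consider $s=S_{12}<1$. The branches at this point are the classes of $\{j:S_{1j}\ge s\}$ under the relation $S_{ij}>s$. Let $i_1=1,i_2,\dots,i_q$ represent the classes seen among the first $k\ge2$ individuals. By (2), individual $k+1$ starts a new class with conditional probability
$$\frac1k\Big(\sum_{l\le q}m_{i_l}(s)-m_1(s-)\Big),\qquad\text{where }m_1(0-)=0 .$$
These lineages agree before $s$, so $m_{i_2}(s)\ge m_1(s-)$. The probability is therefore at least $m_1(s)/k$. Moreover $m_1(S_{12})>0$ almost surely, because $m_1$ is the conditional distribution function of $S_{12}$. The conditional Borel–Cantelli lemma gives infinitely many classes. ∎

### 3.3. Proof of Theorem 2

We first recall why $\mathrm{BS}(m)$ satisfies (2) with $m_i=m$. In the construction of Goldschmidt and Martin [15], vertex $k+1$ of a random recursive tree attaches to a uniform vertex of $\{1,\dots,k\}$. Each edge is cut at rate one, and the labels cut off join the vertex at the root side of that edge.

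At time $t$, each block $B$ of the partition of $\{1,\dots,k\}$ contains exactly one vertex still connected to the root. Given the construction on $\{1,\dots,k\}$, the label $k+1$ therefore belongs to $B$ with probability
$$\frac{(|B|-1)+(1-e^{-t})}{k}.$$
Taking $e^{-t}=m(s)$ gives (2).

For deterministic $m$, rule (2) characterises the law of an array satisfying $S_{il}\ge\min(S_{ij},S_{jl})$. Indeed, given $(S_{ij})_{i,j\le k}$, any two of the events $\{S_{i,k+1}>s\}$ are nested or disjoint. With the empty set they form a $\pi$-system that generates the next row. The law is thus determined by induction on $k$. All limits in Theorem 1 satisfy the displayed inequality, and $\Lambda\ne0$ almost surely under the present assumptions.

If (a) holds, every limit has $m_i=m$ by (1). It is therefore $\mathrm{BS}(m)$, which proves (b). Clearly (b) implies (c).

Assume (c). In any limit, (2) with $k=1,2$ gives
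$$\mathbb P(S_{12}\le s)=\mathbb E[m_1(s)],\qquad\mathbb P(S_{12}\le s,\,S_{13}\le s)=\tfrac12\mathbb E\big[m_1(s)(1+m_1(s))\big].$$
Under $\mathrm{BS}(m)$ these probabilities are $m(s)$ and $\frac12m(s)(1+m(s))$. So $m_1(s)$ has mean $m(s)$ and variance zero. By (1), every subsequential limit of $\bar A_1(s)/\Lambda_T$ equals $\int_0^sm$, which proves (a). ∎

### 3.4. Proof of Theorem 3

The first part is a form of Fisher's fundamental theorem: the derivative of the growth rate is asymptotically a variance. Lemma 1 with $\Psi=1$ and $\mathcal S=\mathcal N_t$, together with Dynkin's formula, gives for almost every $t$
$$\frac d{dt}\mathbb E[\varphi(\Lambda_t);\mathcal N_t\ne\emptyset]=\mathbb P(\mathcal N_t\ne\emptyset)\big(\mathbb E^t[\varphi'(\Lambda_t)V_t]+O(\delta_t)\big).$$
Apply this with $\varphi=1$, and with $\varphi$ equal to the identity on the range of $\Lambda_t$. The quotient rule yields
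$$\frac d{dt}\mathbb E^t[\Lambda_t]=\mathbb E^t[V_t]+O(\delta_t).$$

Since $\Lambda_t$ is bounded and $\sup_{I_n}\delta_t\to0$, the average of $\mathbb E^t[V_t]$ over $I_n$ tends to $0$. Lemma 3 applies to every choice of times in $I_n$, so $\liminf_n\inf_{t\in I_n}\mathbb E^t[V_t]\ge0$. Hence the average of $|\mathbb E^t[V_t]|$ over $I_n$ also tends to $0$. Markov's inequality provides the sets $I_n'$.

For the second part, write
$$\mathbb E^T[Z_{T+h}/Z_T]=\sum_{j\ge0}\frac{h^j}{j!}\,\mathbb E^T[G_T(\mathcal M^jw/w)].$$
These entire functions are locally uniformly bounded, so their coefficients converge to those of $e^{\lambda h}$. Thus $\mathbb E^T[\Lambda_T]\to\lambda$ and $\mathbb E^T[V_T]=-\operatorname{Var}(\Lambda_T)+o(1)$. By Lemma 3, the variance tends to $0$. ∎

### 3.5. Proof of Theorem 4

We return to the original rates. Assumption (H) holds because $R$ is bounded. Let $\Theta=J_1(f)+W(f(1))$.

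For a lineage, let $\eta_\xi(s)$ be its number of $\xi$-steps by time $sT$, divided by $T$. Put $f_\eta=\sum_\xi\xi\eta_\xi$. By the many-to-one formula, expected sums over lineages at time $tT$ can be computed along one line, with weight $\exp(T\int_0^t\rho(f_\eta))$. Along this line the steps form independent Poisson processes of rates $\nu_\xi$. Given the steps, binary splittings occur at rate $2b$.

By Mogulskii's theorem [22, Chapter 5], $\eta$ satisfies a large deviation principle on $[0,t]$ in the uniform norm, with good rate function
$$I_t(\eta)=\int_0^t\sum_\xi\Big(\eta_\xi'\log\frac{\eta_\xi'}{\nu_\xi}-\eta_\xi'+\nu_\xi\Big)ds .$$
Subject to $\sum_\xi\xi\eta_\xi'=v$, the integrand has minimum $\mathsf L(v)$, attained only at $\eta_\xi'=\nu_\xi e^{\xi\cdot\nabla\mathsf L(v)}$. Let $\eta^*$ be this lift of $f$, and put $\tilde J_t(\eta)=\int_0^t\rho(f_\eta)-I_t(\eta)$. Then $\eta^*$ is the unique maximiser of $\tilde J_1(\eta)+W(f_\eta(1))$ subject to $\tilde J_t(\eta)\ge0$ for all $t$.

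**Lemma 4.** *We have $\liminf\mathbb P(\mathcal N_T\ne\emptyset)>0$. For every $\varepsilon>0$, $\mathbb P^T(Z_T\ge e^{T(\Theta-\varepsilon)})\to1$.*

*Proof.* Delay $f$ by a small time $t_1>0$, keeping it at $0$ in the meantime. This adds $\rho(0)t_1$ to the running value of $J$. Now interpolate linearly on a fine grid containing $t_1$. By Jensen's inequality, we obtain a piecewise linear path $h$ that vanishes on $[0,t_1]$ and satisfies
$$J_t(h)\ge\tfrac12\rho(0)\min(t,t_1),\qquad J_1(h)+W(h(1))\ge\Theta-\varepsilon/2 .$$

Fix a small $\theta>0$. Choose $\kappa\in(0,\theta)$ so small that, with probability tending to one, nobody leaves the ball of radius $\theta T$ by time $\kappa T$. This is possible by a first moment bound that ignores deaths. Inside the ball, the population dominates a supercritical birth–death process. So, for some $c_0>0$, each individual alive at a fixed time has a probability bounded below of having $e^{c_0T}$ descendants at time $\kappa T$.

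Up to any fixed time $t_0$, the population size converges to a birth–death process with rates $b(0)$ and $c(0)$. For large $t_0$, that process is either extinct or large with probability close to one. It follows that
$$\liminf\mathbb P(|\mathcal N_{\kappa T}|\ge e^{c_0T})>0,\qquad\mathbb P(0<|\mathcal N_{\kappa T}|<e^{c_0T})\to0 .$$

Cut $[\kappa T,T]$ into blocks with lengths in $[l_0,2l_0]$, on each of which $h(\cdot/T)$ is linear. In a block of length $l$ where $h'=v$, retain those descendants of retained individuals whose displacement is within $\theta l$ of $vl$. At the ends of the blocks, retained individuals lie within $2\theta T$ of $Th(\cdot/T)$.

Take $l_0$ large and then $T$ large. By the many-to-one formula and Cramér's theorem, each retained individual leaves on average at least
$$\exp\{l(\rho(h)-\mathsf L(v)-o_\theta(1))\}$$
retained descendants, where $o_\theta(1)\to0$ as $\theta\to0$. The second moment is bounded by a constant depending on $l_0$. By Chebyshev's inequality, a block that starts with $N$ retained individuals achieves at least $e^{-\theta l}$ times this growth factor, except with probability $O(1/N)$.

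The accumulated exponent at time $tT$ is at least
$$c_0+J_t(h)-J_\kappa(h)-(t-\kappa)\,o_\theta(1).$$
For small $\theta$, this is at least $c_0$ throughout. A union bound over the $O(T)$ blocks shows that all of them succeed with probability tending to one. At time $T$ there are then at least $e^{T(J_1(h)-o_\theta(1))}$ individuals within $2\theta T$ of $Th(1)$. Both assertions follow. ∎

Fix $\varepsilon>0$. Call an individual of $\mathcal N_T$ *bad* if $\|\eta-\eta^*\|_\infty>\varepsilon$, or if for some $s$ the number of binary splittings on its lineage by time $sT$ differs from $2T\int_0^sb(f_\eta)$ by more than $\varepsilon T$.

**Lemma 5.** *For some $\kappa>0$, the bad individuals have total weight at most $e^{T(\Theta-\kappa)}$ with probability tending to one.*

*Proof.* Given the steps, the deviation in the number of splittings has probability at most $e^{-\kappa_0T}$ under the many-to-one law, for some $\kappa_0>0$ and all large $T$. Choose an open ball $B^*$ about $\eta^*$, of radius less than $\varepsilon$, in which the expected total weight is at most $e^{T(\Theta+\kappa_0/2)}$. The bad individuals with path in $B^*$ then have expected weight at most $e^{T(\Theta-\kappa_0/2)}$.

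The set $\mathcal K=\{I_1\le\|\rho\|_\infty+1\}$ is compact. For $\eta\in\mathcal K\setminus B^*$ there are two cases.

- If $\tilde J_t(\eta)<0$ for some $t$, the expected number of individuals at time $tT$ whose paths lie in a small ball about $\eta$ is exponentially small.
- Otherwise $\tilde J_1(\eta)+W(f_\eta(1))<\Theta$. The expected weight in a small ball about $\eta$ then has exponential rate strictly below $\Theta$.

Both statements follow from the large deviation upper bound and lower semicontinuity. Finitely many such open balls, together with $B^*$, cover $\mathcal K$. The expected number of individuals with path outside their union is at most $e^{-T+o(T)}$. Markov's inequality completes the proof. ∎

By Lemmas 4 and 5, the share of the weight held by bad individuals tends to $0$ under $\mathbb P^T$. Every other individual has weight at most $e^{T(W(f(1))+C\varepsilon)}$. Since $J_1(f)>0$, taking $\varepsilon$ small shows that $\pi_T\to0$.

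As $\varepsilon$ is arbitrary, $X_{v_1}/T\to f(1)$ in probability. For $x/T\to f(1)$,
$$g(x)=\rho(x/T)+\sum_\xi\nu_\xi\big(e^{T(W((x+\xi)/T)-W(x/T))}-1\big)\to\lambda,$$
and consequently $g_2(x)=\mathcal M(wg)(x)/w(x)\to\lambda^2$. Hence $\Lambda_T\to\lambda$ and (H1) holds.

Finally, the deaths along the sampled lineage are its steps and its binary splittings, and the total event rate is $b+c+\sum_\xi\nu_\xi$. Therefore, in probability,
$$\bar A_1(s)\to\sum_\xi\eta^*_\xi(s)+\int_0^s\Big((b-c)(f)-\sum_\xi\nu_\xi\Big)dr=\int_0^s\big(\rho(f)+\mathsf H(\nabla\mathsf L(f'))\big)\,dr .$$
By Theorem 1, the last integrand divided by $\lambda$ agrees almost everywhere with a distribution function. Theorem 2 now gives the result. ∎

### 3.6. An explicit clock

Take $d=1$, steps $\pm1$ at rate $\nu$ each, and $W(y)=\beta y$ with $\beta\ge0$. Let $\rho(y)=\rho_0+y$, with $\rho_0>0$, truncated outside a large interval. Since $\mathsf L$ is superlinear, feasible paths remain in a bounded interval that does not depend on the truncation. We truncate outside that interval.

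Let $p_0>0$ solve $2\nu(p_0\sinh p_0-\cosh p_0+1)=\rho_0$, and define $\bar p(s)$ by
$$\int_{p_0}^{\bar p(s)}q\coth q\,dq=s .$$
Suppose that $p_0<\beta+1$ and $\bar p(1)>\beta$. For uniform sampling this means $\rho_0<2\nu(1-e^{-1})$. There is then a unique $s_*\in(0,1)$ with $\bar p(s_*)=\beta+1-s_*$. We claim that the limiting genealogy is $\mathrm{BS}(m)$ with
$$m(s)=\frac{\bar p(s\wedge s_*)\sinh\bar p(s\wedge s_*)}{\bar p(s_*)\sinh\bar p(s_*)}.\tag{12}$$

To check this, let $p=\bar p$ on $[0,s_*]$ and $p(s)=\beta+1-s$ afterwards. Define $f$ by $f(0)=0$ and $f'=2\nu\sinh p$, so that $p=\mathsf L'(f')$. Differentiation gives the following facts.

- We have $\rho(f)=\mathsf L(f')$ on $[0,s_*]$, and $\rho(f)>\mathsf L(f')$ afterwards. So $f$ is feasible and $J_1(f)>0$.
- The energy $\rho(f)+\mathsf H(p)$ equals $2\nu p\sinh p$ on $[0,s_*]$ and is constant afterwards. Thus it equals $\lambda m$, with $\lambda>0$.
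- We have $(p/m)'=-1/m$ and $p(1)=\beta$.

Since $1/m$ decreases to $1$, integration by parts gives, for every feasible $h$,
$$J_1(h)+\beta h(1)\le\int_0^1\frac{\rho_0+h-\mathsf L(h')}{m}\,ds+\beta h(1),$$
with equality for $h=f$. The right side is strictly concave in $h$, and the third fact says that $f$ is its critical point. So $f$ is the unique maximiser, and Theorem 4 gives (12).

The time $s_*$ increases strictly with $\beta$. Different sampling weights therefore produce different clocks for the same population, while the coalescent that they time-change remains the same.

## References

1. M. Aizenman and P. Contucci. On the stability of the quenched state in mean-field spin-glass models. *J. Stat. Phys.* 92 (1998).
2. O. Angtuncio Hernández, S. C. Harris and J. C. Pardo. Sampling schemes of multitype continuous-time Bienaymé–Galton–Watson trees and limiting critical genealogies. arXiv:2502.04588.
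3. O. Angtuncio Hernández, J. C. Pardo and S. C. Harris. Uniform sampling of multitype continuous-time Bienaymé–Galton–Watson trees. arXiv:2605.11264.
4. J. Berestycki, É. Brunet, J. W. Harris, S. C. Harris and M. I. Roberts. Growth rates of the population in a branching Brownian motion with an inhomogeneous breeding potential. *Stochastic Process. Appl.* 125 (2015).
5. J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. *Ann. Probab.* 41 (2013).
6. D. Blackwell and J. B. MacQueen. Ferguson distributions via Pólya urn schemes. *Ann. Statist.* 1 (1973).
7. E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. *Comm. Math. Phys.* 197 (1998).
8. A. Bovier and I. Kurkova. Derrida's generalized random energy models 2: models with continuous hierarchies. *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).
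9. É. Brunet, B. Derrida, A. H. Mueller and S. Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. *Phys. Rev. E* 76 (2007).
10. N. Champagnat, S. Méléard, S. Mirrahimi and V. C. Tran. From stochastic individual-based models to free-boundary Hamilton–Jacobi equations. arXiv:2604.06516.
11. D. Cheek and S. G. G. Johnston. Ancestral reproductive bias in branching processes. *J. Math. Biol.* 86 (2023).
12. R. Durrett, J. Foo, K. Leder, J. Mayberry and F. Michor. Intratumor heterogeneity in evolutionary models of tumor progression. *Genetics* 188 (2011).
13. F. Foutel-Rodier and E. Schertzer. Convergence of genealogies through spinal decomposition with an application to population genetics. *Probab. Theory Related Fields* 187 (2023).
14. S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. *J. Phys. A* 31 (1998).
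15. C. Goldschmidt and J. B. Martin. Random recursive trees and the Bolthausen–Sznitman coalescent. *Electron. J. Probab.* 10 (2005).
16. S. C. Harris, S. G. G. Johnston and M. I. Roberts. The coalescent structure of continuous-time Galton–Watson trees. *Ann. Appl. Probab.* 30 (2020).
17. S. C. Harris, S. G. G. Johnston and J. C. Pardo. Universality classes for the coalescent structure of heavy-tailed Galton–Watson trees. *Ann. Probab.* 52 (2024).
18. S. G. G. Johnston. The genealogy of Galton–Watson trees. *Electron. J. Probab.* 24 (2019).
19. J. Krasnowska, P. Jenkins and A. Johansen. On the coalescence time distribution in multi-type supercritical branching processes. arXiv:2603.11990.
20. R. A. Neher and O. Hallatschek. Genealogies of rapidly adapting populations. *Proc. Natl. Acad. Sci. USA* 110 (2013).
21. J. Schweinsberg. Rigorous results for a population model with selection II: genealogy of the population. *Electron. J. Probab.* 22 (2017).
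22. A. Dembo and O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.
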